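\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[Thm]{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\BW}{\mathbb{W}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\sVec}{\mathrm{sVec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
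\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\coev}{coev}

\begin{document}
\title{Property F, unitarity and weak integrality of braided fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a braided fusion category over $\BC$ has property F exactly when all of its Galois conjugates are unitary. In particular, property F implies weak integrality with no pivotality, positivity or nondegeneracy assumption, which settles one direction of the property F conjecture. We prove both directions for multiplicity-free categories. In general, we show that the remaining direction is equivalent to the unitarity of all weakly integral fusion categories.
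\end{abstract}
\maketitle

\section{Introduction}
Each object $X$ of a braided fusion category $\CC$ gives a sequence of braid group representations
\[
\rho^X_n:B_n\longrightarrow \Aut_\CC(X^{\otimes n}).
\]
When all of them have finite image, $X$ is said to have \emph{property F}, and $\CC$ has property F when all its objects do. According to the property F conjecture \cite{RSW09,NR11}, the categories with property F are exactly the \emph{weakly integral} ones, those with $\FPdim(\CC)\in\BZ$.

Finiteness is known for group-theoretical categories \cite{ERW08}, for families of metaplectic categories \cite{RW17,GRR20}, and more generally for weakly group-theoretical categories \cite{GN21}. These proofs rely on structural descriptions that are not available for an arbitrary weakly integral category.

The first general results in the opposite direction are recent. Li and Ruan \cite{LR26} deduced weak integrality from property F when $\CC$ has a pivotal structure with positive dimensions on $\CC'\cap\CC_{\mathrm{ad}}$, where $\CC'$ is the M\"uger center and $\CC_{\mathrm{ad}}$ the adjoint subcategory. Asher, Berean-Dutcher, C\'ordova, Parra-Martinez and Tuddenham \cite{ABCPT26} obtained this independently. Li and Ruan also showed that their positivity condition is automatic only if every braided fusion category admits a pivotal structure, which is an open problem. We remove both assumptions, and we strengthen the conclusion to a condition that is necessary and sufficient.

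\begin{Thm}\label{thm:main}
A braided fusion category $\CC$ over $\BC$ has property F if and only if every Galois conjugate of $\CC$ admits a unitary structure. In particular, every braided fusion category with property F is weakly integral.
\end{Thm}

\begin{Cor}\label{cor:object}
If a simple object $X$ of any braided fusion category has property F, then $\FPdim(X)^2\in\BZ$.
\end{Cor}

Theorem \ref{thm:main} also yields finiteness in cases where no classification is at hand. Call $\CC$ \emph{multiplicity-free} if $\dim\Hom(c,a\otimes b)\le1$ for all simple $a,b,c$.

\begin{Thm}\label{thm:mf}
Every pseudounitary multiplicity-free braided fusion category is unitary. Consequently, a multiplicity-free braided fusion category has property F if and only if it is weakly integral.
\end{Thm}

Theorem \ref{thm:main} rests on two statements about an arbitrary braided fusion category, one for the archimedean places and one for the finite places:
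\begin{itemize}
\item if the braid representations of $\CC$ are unitarizable, then $\CC$ is unitary (Theorem \ref{thm:unitary});
\item the eigenvalues of every braid are algebraic integers (Theorem \ref{thm:integral}).
\end{itemize}

For the first, we start as \cite{LR26} do from the involution that invariant inner products induce on the span of the braids. The arguments of \cite{LR26,ABCPT26} continue with a trace estimate at a simple object representing the Frobenius--Perron character, and their assumptions serve to produce that object. We use a rank estimate instead. After many auxiliary strands are added, the projection onto the transparent part of an object agrees, up to small relative rank, with the projection onto the fixed vectors of a group of braids. This extends the involution to cups and caps. The Doplicher--Roberts theorem then extends it to all morphisms.

For the second, we use the symmetric differentials that the harmonic maps of Gromov and Schoen \cite{GS92} attach to a $p$-adic local system. Deducing integrality from their vanishing is a known strategy; see for instance \cite{BKT13}. Configuration spaces carry many symmetric differentials, but we show that compatibility with cabling and semisimplicity of the fusion algebra force ours to vanish. Theorem \ref{thm:mf} uses in addition Godfard's Hodge structures on conformal blocks \cite{God24}, on which Theorem \ref{thm:main} does not depend.

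We do not prove that weak integrality implies property F in general. We show that this implication holds if and only if every weakly integral fusion category is unitary.

Section \ref{sec:prelim} fixes notation and collects known results. Section \ref{sec:unitary} proves the rank estimate and constructs the unitary structure. Section \ref{sec:integral} proves integrality and Theorem \ref{thm:main}. Section \ref{sec:mf} treats multiplicity-free categories, and Section \ref{sec:equiv} contains the equivalence just mentioned.

\section{Preliminaries}\label{sec:prelim}
Our general references are \cite{ENO05,EGNO,DGNO}. Categories are $\BC$-linear, and we suppress associativity and unit constraints.

\subsection{Fusion categories}
Let $\Irr(\CC)$ be a set of representatives of the simple objects of a fusion category $\CC$. For $a\in\Irr(\CC)$ we take the dual $a^*$ in $\Irr(\CC)$. Put
\[
Z=\bigoplus_{a\in\Irr(\CC)}a,\qquad \delta=\FPdim(Z),\qquad H(Y)=\Hom(Z,Y).
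\]
The functor $H$ is exact and faithful, and $\dim H(Y)$ is the length of $Y$. Hence
\begin{equation}\label{eq:length}
\delta^{-1}\FPdim(Y)\le\dim H(Y)\le\FPdim(Y).
\end{equation}
A \emph{word} is a finite sequence in $\Irr(\CC)$, and it also stands for the tensor product of its letters. Thus $Z^{\otimes n}$ is the direct sum of the words $W$ of length $n$. We write $1_W\in\End(Z^{\otimes n})$ for the corresponding idempotents.

Adjoints are denoted by $\dagger$. An antilinear involution $\dagger$ on an algebra or a category is \emph{positive} if $\sum_if_i^\dagger f_i=0$ forces every $f_i=0$. A category with finite-dimensional Hom spaces and a positive involution is a $C^*$-category. A finite-dimensional algebra with involution is a $C^*$-algebra as soon as $x^\dagger x=0$ forces $x=0$. We call $\CC$ \emph{unitary} if it is monoidally equivalent to a $C^*$-tensor category.

A unitary fusion category is \emph{pseudounitary}, that is, $\dim(\CC)=\FPdim(\CC)$. A pseudounitary category has a spherical structure with positive dimensions. A weakly integral category is pseudounitary, and $\FPdim(a)^2\in\BZ$ for its simple objects $a$ \cite[Section 8]{ENO05}.

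\subsection{Braided fusion categories}
Let $\CC$ have braiding $c$. An object $Y$ is \emph{transparent} if $c_{X,Y}c_{Y,X}=\id$ for all $X$, and such objects form the M\"uger center $\CC'$. Let $p_Y\in\End(Y)$ be the projection onto the sum of the transparent isotypic components of $Y$. It is natural in $Y$.

Let $\Rep(G)$ be the maximal Tannakian subcategory of $\CC'$, which has index at most two by \cite{Del02}. The de-equivariantization $\CC_G$ is a braided fusion category with M\"uger center $\Vect$ or $\sVec$. There is a dominant braided tensor functor $\CC\to\CC_G$, we have $\CC\simeq(\CC_G)^G$, and passing to $\CC_G$ divides both $\dim$ and $\FPdim$ by $|G|$ \cite[Section 4]{DGNO}. If $\CC'\simeq\sVec$, the transparent fermion fixes no simple object \cite[Proposition 2.6]{ENO11}. Therefore, when $\CC'$ is $\Vect$ or $\sVec$,
\begin{equation}\label{eq:jones}
\im p_{a\otimes a^*}\cong\one\qquad\text{for all }a\in\Irr(\CC).
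\end{equation}

Every double braiding $c_{X,Y}c_{Y,X}$ has finite order by Vafa's theorem \cite{Et02}, applied if necessary to the sphericalization of $\CC$. So does every full twist, being a product of commuting double braidings. By Galindo's theorem \cite{Gal14}, every braiding on a unitary fusion category is unitary.

\begin{lem}\label{lem:equiv}
If a finite group $G$ acts on a unitary fusion category $\DD$, then $\DD^G$ is unitary.
\end{lem}
\begin{proof}
Reutter \cite{Reu23} proved that the 2-groupoid of unitary fusion categories, unitary monoidal equivalences and unitary monoidal isomorphisms embeds fully faithfully into the 2-groupoid of fusion categories. So we may assume that the action $g\mapsto T_g$ is unitary. The equivariant objects $(X,u_g:T_gX\to X)$ with all $u_g$ unitary form a $C^*$-tensor category. For an arbitrary equivariant object, $h=\sum_gu_gu_g^\dagger$ is positive and invertible, and $u_gT_g(h)u_g^\dagger=h$. The isomorphic structure $h^{-1/2}u_gT_g(h^{1/2})$ is then unitary.
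\end{proof}

\subsection{Galois conjugation and property F}\label{ssec:galois}
In suitable bases, the associativity and braiding coefficients of $\CC$ lie in a number field $k$, by Ocneanu rigidity \cite[Section 2]{ENO05}. Applying $\sigma\in\Aut(\BC)$ to them gives the Galois conjugate $\CC^\sigma$. This preserves the fusion rules and property F, and $\dim(\CC^\sigma)=\sigma(\dim\CC)$. As observed in \cite[Lemma 3.1]{LR26}, it follows that
\begin{equation}\label{eq:galois}
\CC\text{ is weakly integral}\iff\text{every }\CC^\sigma\text{ is pseudounitary}.
\end{equation}
Indeed, the right side makes the algebraic integer $\dim(\CC)=\FPdim(\CC)$ Galois invariant.

Following \cite{LR26}, call $X$ \emph{unitarizable} if each $H(X^{\otimes n})$ has a $B_n$-invariant inner product. Equivalently, each group $\rho_n^X(B_n)$ has compact closure. Property F implies unitarizability. Both properties pass to direct summands and to images under braided tensor functors. They also pass from $X$ to every object of the fusion subcategory $\langle X\rangle$ that it generates (compare \cite{NR11,ABCPT26}). To see this, note that such an object is a summand of some $Y=\bigoplus_iX^{\otimes n_i}$. The pure braid group $PB_n$ has finite index in $B_n$, and it acts on $Y^{\otimes n}$ by a direct sum of cablings of the representations $\rho^X_m$.

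\section{Rank estimates and unitary structures}\label{sec:unitary}
Here we prove that unitarizable braid representations come from a unitary structure on the category. The inner products for different $n$ are not assumed to be compatible with one another. We build the adjoint in three steps:
\begin{itemize}
\item on the algebras generated by braids and the projections $p_Y$, using a rank estimate;
\item on the category $\TT$ obtained by adding cups and caps, using \eqref{eq:jones};
\item on all of $\CC$, by applying the Doplicher--Roberts theorem to the transparent part of $\TT$.
\end{itemize}

For an object $Y$ and $1\le j\le m$, define automorphisms $t_j^{(m)}$ of $Y\otimes Z^{\otimes m}$ by
\[
t_1^{(m)}=c_{Z,Y}c_{Y,Z}\otimes\id,\qquad
t_j^{(m)}=(c_{Z,Y}\otimes\id)\bigl(\id_Z\otimes t_{j-1}^{(m-1)}\bigr)(c_{Z,Y}\otimes\id)^{-1}\quad(j\geq2).
\]
So $t_j^{(m)}$ moves $Y$ around the $j$th copy of $Z$, and it is natural in $Y$. Let $\Fix_m(Y)$ be the intersection of the kernels of the $t_j^{(m)}-\id$, with $\Fix_0(Y)=Y$.

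\begin{lem}\label{lem:fix}
If $a$ is simple and not transparent, then
\[
\FPdim(\Fix_m(a))\le(\delta-\delta^{-1})^m\FPdim(a).
\]
\end{lem}
\begin{proof}
Put $U=Z^{\otimes(m-1)}$ and $V=\Fix_{m-1}(a)\subseteq a\otimes U$. The endomorphism $g=c_{a,Z}c_{Z,a}-\id$ of $Z\otimes a$ is nonzero. The isomorphism $c_{Z,a}\otimes\id_U$ identifies $\Fix_m(a)$ with the kernel of the restriction of $g\otimes\id_U$ to $Z\otimes V$. Let $I$ be the image of this restriction.

Let $\iota:S\to V$ be a simple subobject. Bending $U$ turns $\iota:S\to a\otimes U$ into a nonzero morphism $\iota':S\otimes U^*\to a$, which is an epimorphism since $a$ is simple. Thus $g\circ(\id_Z\otimes\iota')\ne0$, and bending back gives $(g\otimes\id_U)(\id_Z\otimes\iota)\ne0$. Consequently the morphism $V\to Z^*\otimes I$, obtained by bending $Z$ in $Z\otimes V\to I$, kills no simple subobject. It is therefore a monomorphism, so $\FPdim(I)\ge\delta^{-1}\FPdim(V)$ and
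\[
\FPdim(\Fix_m(a))=\delta\FPdim(V)-\FPdim(I)\le(\delta-\delta^{-1})\FPdim(V).\qedhere
\]
\end{proof}

Until Theorem \ref{thm:unitary} we make the following assumption.
\begin{itemize}
\item[$(*)$] The M\"uger center $\CC'$ is $\Vect$ or $\sVec$. Each $H(Z^{\otimes n})$ carries a nondegenerate $B_n$-invariant Hermitian form for which the idempotents $1_W$ are self-adjoint.
\end{itemize}
We speak of the \emph{definite case} when these forms are positive definite. Indefinite forms will be needed in Section \ref{sec:mf}.

Fix $n$ and put $H_m=H(Z^{\otimes(n+m)})$. The sequences $(x_m)\in\prod_m\End_\BC(H_m)$ with $\rank x_m=o(\delta^m)$ form a two-sided ideal that is closed under adjoints. Let $(M_n,\dagger)$ be the quotient. In the definite case its involution is positive, because $\ker\sum_ix_i^\dagger x_i=\bigcap_i\ker x_i$ on a Hilbert space. If $x\in\End(Z^{\otimes n})$ is nonzero, then $x\otimes\id_{Z^{\otimes m}}$ has rank at least $\delta^{m-1}$ on $H_m$ by \eqref{eq:length}. We obtain an embedding of algebras
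\begin{equation}\label{eq:embed}
\End(Z^{\otimes n})\hookrightarrow M_n.
\end{equation}
Let $A_n\subseteq\End(Z^{\otimes n})$ be generated by the braids, the idempotents $1_W$, and the idempotents $\id_{Z^{\otimes(n-l)}}\otimes p_{Z^{\otimes l}}$ for $l\le n$.

\begin{lem}\label{lem:algebra}
The subalgebra $A_n\subseteq M_n$ is closed under $\dagger$. Braids are unitary and the generating idempotents are self-adjoint. The maps $x\mapsto x\otimes\id_Z$ and $x\mapsto\id_Z\otimes x$ send $A_n$ to $A_{n+1}$ and commute with $\dagger$.
\end{lem}
\begin{proof}
By $(*)$, braids are unitary and the $1_W$ are self-adjoint. Consider $p=\id\otimes p_{Z^{\otimes l}}$ acting on $H_m$. Let $t_1,\dots,t_m$ be the operators on $H_m$ given by $\id\otimes t_j^{(m)}$ for $Y=Z^{\otimes l}$. They are images of elements of $B_{n+m}$, so they preserve the form. They commute with $p$ and restrict to the identity on $\im p$. Their common fixed space is thus $\Phi=\im p\oplus N$ with $N\subseteq\ker p$. Decomposing $Z^{\otimes l}$ into simple objects and using Lemma \ref{lem:fix}, we get
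\[
\dim N\le\delta^n(\delta-\delta^{-1})^m=o(\delta^m).
\]
The space $\Phi^\perp=\sum_j\im(t_j^{-1}-1)$ lies in $\ker p$. It has codimension $\dim N$ there, because the form is nondegenerate. Since $\Phi^\perp$ is orthogonal to $\im p$, it is killed by $p^\dagger$. Hence $p^\dagger(1-p)$ has rank at most $\dim N$ on $H_m$. In $M_n$ this says $p^\dagger=p^\dagger p$, so $p$ is self-adjoint.

The last assertion can be checked on generators, since $p\otimes\id_Z$ is conjugate to $\id_Z\otimes p$ by a braid.
\end{proof}

For words $U,W$ of length $n$, put $A(U,W)=1_WA_n1_U\subseteq\Hom(U,W)$. For words of different lengths put $A(U,W)=0$. Inspecting the generators shows that $A(U,W)=0$ unless $W$ is a permutation of $U$.

\begin{lem}\label{lem:tangle}
There is a rigid braided linear monoidal subcategory $\TT$ of $\CC$, whose objects are the words, which contains all $A(U,W)$ and carries a monoidal involution extending $\dagger$. In the definite case this involution is positive.
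\end{lem}
\begin{proof}
Choose one representative $a$ in each set $\{a,a^*\}$. By \eqref{eq:jones} there are $u_a:\one\to a\otimes a^*$ and $v_a:a\otimes a^*\to\one$ with $v_au_a=1$ and $u_av_a=p_{a\otimes a^*}$. For a list $\alpha=(a_1,\dots,a_r)$ of representatives, let $[\alpha]$ be the word $a_1a_1^*\cdots a_ra_r^*$, and put $u_\alpha=\bigotimes_iu_{a_i}$ and $v_\alpha=\bigotimes_iv_{a_i}$. For any word $U$, the idempotent $e_\alpha=\id_U\otimes u_\alpha v_\alpha$ is a self-adjoint element of $A(U[\alpha],U[\alpha])$.

Call $f:U\to W$ and $g:W\to U$ an \emph{adjoint pair} if
\begin{equation}\label{eq:pair}
f=(\id_W\otimes v_\beta)\,y\,(\id_U\otimes u_\alpha),\qquad g=(\id_U\otimes v_\alpha)\,y^\dagger\,(\id_W\otimes u_\beta)
\end{equation}
for some lists $\alpha,\beta$ and some $y\in A(U[\alpha],W[\beta])$. This relation is symmetric in $f$ and $g$. Without changing $f$ or $g$, we may append the same list to $\alpha$ and $\beta$, replacing $y$ by $y\otimes\id$. We may also reorder either list, composing $y$ with a braid. If $y\ne0$, then $U$, $W$ and $\alpha$ determine $\beta$ up to order. Hence two adjoint pairs $(f,g)$ and $(f',g')$ between $U$ and $W$ can be written with the same lists, and $(f+\lambda f',g+\bar\lambda g')$ is an adjoint pair for $\lambda\in\BC$.

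Adjoint pairs are clearly stable under $\id_V\otimes-$ for a word $V$. They are stable under $-\otimes\id_V$, as one sees by replacing $y$ with
\[
(\id_W\otimes c_{V,[\beta]})^{-1}(y\otimes\id_V)(\id_U\otimes c_{V,[\alpha]}).
\]
If $f':W\to V$ and $g'$ are given by $(\alpha',\beta',y')$, then $(f'f,gg')$ is the adjoint pair given by the lists $\alpha\alpha'$, $\beta'\beta$ and the element
\[
(y'\otimes\id_{[\beta]})(\id_W\otimes c_{[\beta],[\alpha']})(y\otimes\id_{[\alpha']}).
\]
Both statements follow from naturality of the braiding and Lemma \ref{lem:algebra}.

In \eqref{eq:pair}, $f=0$ if and only if $e_\beta ye_\alpha=0$, and $g=0$ if and only if $(e_\beta ye_\alpha)^\dagger=0$. So $g$ is determined by $f$. Let $\TT$ consist of the morphisms $f$ that occur in adjoint pairs, and put $f^\dagger=g$. This is a braided monoidal subcategory with a monoidal involution. It contains $u_a$, $v_a$, $c_{a,a^*}u_a$ and $v_ac_{a,a^*}^{-1}$. These span the four lines of morphisms between $\one$ and $a\otimes a^*$ or $a^*\otimes a$. Thus $\TT$ contains the evaluations and coevaluations of all letters, and it is rigid.

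Finally, suppose $\sum_if_i^\dagger f_i=0$ in the definite case. Write the $f_i$ as in \eqref{eq:pair} with a common $\alpha$, and put $x_i=e_{\beta_i}y_ie_\alpha$. Then $\sum_ix_i^\dagger x_i=0$ in some $M_n$. Hence every $x_i$ vanishes, and so does every $f_i$.
\end{proof}

The last step is close in spirit to M\"uger's crossed product construction \cite{Mu00}.

\begin{prop}\label{prop:definite}
In the definite case of $(*)$, the category $\CC$ is unitary.
\end{prop}
\begin{proof}
Complete $\TT$ under direct sums and self-adjoint idempotents. The result is a rigid $C^*$-tensor category with simple unit and unitary braiding, and it has a faithful braided tensor functor $F$ to $\CC$. Let $\CS$ be the full subcategory of objects $S$ with $F(S)$ transparent. It is a rigid symmetric $C^*$-tensor category, closed under sums and subobjects, with countably many simple objects. By the Doplicher--Roberts theorem \cite{DR89} (see \cite{Mu07} for the super case), it has a unitary symmetric tensor functor $\omega$ to finite-dimensional super Hilbert spaces.

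Since $\CC'$ is a full symmetric subcategory of $\sVec$, the restriction $F|_\CS$ is a second super fiber functor. The two are monoidally isomorphic, by the usual Tannakian argument. Namely, such isomorphisms correspond to homomorphisms $\Lambda\to\BC$, where $\Lambda=\bigoplus_{S\in\Irr(\CS)}\omega(S)^*\otimes F(S)$ is the coend, a nonzero supercommutative algebra \cite{Del02}. The quotient of $\Lambda$ by a maximal ideal is a field of countable dimension over $\BC$, so it equals $\BC$.

This identifies $\Hom_\CC(FS,FS')$ with the even linear maps $\omega(S)\to\omega(S')$. So all these morphisms of $\CC$ acquire adjoints, compatibly with composition, with tensor products and with the involution of $\CS$. For a word $W$ put $E(W)=\Hom_\CC(\one,W)$. Each $\xi\in E(W)$ factors through the image under $F$ of the object $(W,p_W)\in\CS$, and so has an adjoint $\xi^\dagger:W\to\one$. Using the naturality of $p$ and the isometry $(W,p_W)\otimes(V,p_V)\to(WV,p_{WV})$ of $\CS$, we obtain
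\begin{equation}\label{eq:vectors}
(t\xi)^\dagger=\xi^\dagger t^\dagger\quad(t\in\TT),\qquad(\xi\otimes\eta)^\dagger=\xi^\dagger\otimes\eta^\dagger,\qquad \xi^\dagger\xi>0\quad(\xi\ne0).
\end{equation}
In particular $\langle\eta,\xi\rangle=\xi^\dagger\eta$ is an inner product on $E(W)$.

Say that a morphism $f:U\to W$ of $\CC$ between words has \emph{adjoint} $g:W\to U$ if, for all words $L$ and $R$, the maps $\id_L\otimes f\otimes\id_R$ and $\id_L\otimes g\otimes\id_R$ between $E(LUR)$ and $E(LWR)$ are Hilbert space adjoints. A morphism $f$ is determined by $(f\otimes\id_{U^*})\coev_U$. So adjoints are unique, and the morphisms that have one form a linear monoidal subcategory with a positive monoidal involution. By \eqref{eq:vectors} it contains $\TT$. It also contains each $\xi\in E(W)$. Indeed,
\[
\langle\zeta,\xi\otimes\eta\rangle=(\xi^\dagger\otimes\eta^\dagger)\zeta=\langle(\xi^\dagger\otimes\id_R)\zeta,\eta\rangle\qquad(\zeta\in E(WR),\ \eta\in E(R)),
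\]
and a nonempty $L$ is moved to the right by a braiding, which is unitary. Every $f:U\to W$ is obtained from $(f\otimes\id)\coev_U\in E(WU^*)$ and an evaluation in $\TT$. So every morphism between words has an adjoint. The words thus form a $C^*$-tensor category, whose completion under sums and projections is equivalent to $\CC$.
\end{proof}

\begin{Thm}\label{thm:unitary}
An object $X$ of a braided fusion category is unitarizable if and only if $\langle X\rangle$ is unitary. In particular, a braided fusion category is unitary if and only if all its objects are unitarizable.
\end{Thm}
\begin{proof}
Put $\CC=\langle X\rangle$. If $\CC$ is unitary, so is its braiding \cite{Gal14}, and $X$ is unitarizable. Conversely, let $X$ be unitarizable. By Section \ref{ssec:galois}, so is every object of $\CC$ and of $\CC_G$. In $\CC_G$, take an inner product on $H(Z^{\otimes n})$ for which distinct words are orthogonal, and average it over the compact closure of the braid image. That group permutes the summands $H(W)$, so they remain orthogonal. We are in the definite case of $(*)$. Hence $\CC_G$ is unitary by Proposition \ref{prop:definite}, and $\CC$ is unitary by Lemma \ref{lem:equiv}.
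\end{proof}

\section{Symmetric differentials and integrality}\label{sec:integral}
In this section $\CC$ is an arbitrary braided fusion category. We show that its braid representations have integral eigenvalues, in two steps:
\begin{itemize}
\item the obstruction to $p$-adic boundedness is encoded in polynomials whose degree does not depend on the number of strands;
\item repeating a strand colored by an idempotent of the fusion algebra makes such a polynomial vanish on more hyperplanes than its degree allows.
\end{itemize}

Let $K$ be a finite extension of $\BQ_p$. A \emph{pluriharmonic norm} on a $K$-local system of rank $N$ is an equivariant pluriharmonic map from the universal cover to the building of norms on $K^N$. The following result goes back to Gromov--Schoen \cite{GS92} and Eyssidieux \cite{Eys04}. We refer to \cite[Theorems A--C]{DM24} for existence and uniqueness, and to \cite{BBT24} for the formulation with norms and the compatibility with pullback. There the symmetric functions below appear as the coefficients of the characteristic polynomial of the norm.

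\begin{Thm}\label{thm:GS}
A semisimple $K$-local system $\BV$ on a connected smooth complex projective variety $M$ has a pluriharmonic norm. Near each point of an open set of full measure, the norm is diagonal in a flat basis $v_1,\dots,v_N$, and the forms $\omega_j=\partial\log\|v_j\|$ are holomorphic. The symmetric functions of $\omega_1,\dots,\omega_N$ extend to holomorphic symmetric differentials on $M$. They do not depend on the pluriharmonic norm, and they commute with pullback along morphisms of smooth projective varieties.
\end{Thm}

For $d\geq1$ put $s_d(\BV)=\sum_j\omega_j^d\in H^0(M,\mathrm{Sym}^d\Omega_M^1)$. For general $\BV$, define $s_d(\BV)$ using the semisimplification $\BV^{\mathrm{ss}}$. Pullbacks of semisimple local systems on smooth projective varieties are semisimple \cite{Sim92}, and direct sums of pluriharmonic norms are pluriharmonic. Thus
\begin{equation}\label{eq:functorial}
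s_d(f^*\BV)=f^*s_d(\BV),\qquad s_d(\BV\oplus\BW)=s_d(\BV)+s_d(\BW).
\end{equation}
If all the $\omega_j$ vanish, the harmonic map has zero energy and is constant. Then the monodromy of $\BV^{\mathrm{ss}}$ fixes a norm, so all monodromy eigenvalues of $\BV$ have absolute value one.

Call a local system on a connected smooth quasi-projective variety $U$ \emph{finite at infinity} if its monodromy around every punctured disc $\Delta^*\to U$ that is meromorphic at $0$ has finite order. It suffices to test one transversal disc for each boundary divisor of a normal crossing compactification. So the condition may be checked on a dense Zariski open subset. By Selberg's lemma, such a local system has torsion-free monodromy on a finite \'etale Galois cover $U'\to U$. It therefore extends to a smooth projective compactification of $U'$. By \eqref{eq:functorial} and resolution of indeterminacy, the differentials $s_d$ of the extension descend to $U$, are independent of the choices, and again satisfy \eqref{eq:functorial}. They vanish when the monodromy is finite.

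Now let $K$ be the completion of the field of definition $k$ at a finite place. Let $\Conf_{n+1}$ be the space of tuples $(z_0,\dots,z_n)$ of distinct complex numbers. The action of $PB_{n+1}$ on the $k$-form of $H(Y\otimes X_1\otimes\dots\otimes X_n)$ defines a $K$-local system $\BV(Y;X_1,\dots,X_n)$ on $\Conf_{n+1}$. It is finite at infinity. Indeed, along a meromorphic disc the orders of the functions $z_i-z_j$ sort the points into nested clusters. The resulting braid is conjugate to a product of powers of the full twists of these clusters, and these twists commute and act with finite order.

Fix $Y$ and $d\ge1$. Evaluating on the vector field $\partial/\partial z_0$ gives a holomorphic function
\[
q(X_1,\dots,X_n)=s_d\bigl(\BV(Y;X_1,\dots,X_n)\bigr)(\partial/\partial z_0)
\]
on $\Conf_{n+1}$. By \eqref{eq:functorial} it is additive in each $X_i$. It is unchanged when the $X_i$ and the $z_i$, $i\ge1$, are permuted simultaneously, since the braiding identifies the local systems involved.

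\begin{lem}\label{lem:poly}
The function $q(X_1,\dots,X_n)$ is a homogeneous polynomial of degree $d$ in the variables $y_i=(z_i-z_0)^{-1}$, $1\le i\le n$, and
\begin{equation}\label{eq:cable}
q(X_1,X_2,X_3,\dots,X_n)\big|_{y_2=y_1}=q(X_1\otimes X_2,X_3,\dots,X_n).
\end{equation}
\end{lem}
\begin{proof}
The affine maps $z\mapsto\lambda z+\mu$ act on $\Conf_{n+1}$ by maps homotopic to the identity, so they preserve $s_d$. Hence $q(\lambda z+\mu)=\lambda^{-d}q(z)$. Thus $q$ is a holomorphic function of $y\in\BC^n$, homogeneous of degree $d$, defined away from the hyperplanes $y_i=y_j$ and $y_i=0$.

Let $r$ be a common multiple of the orders of the double braidings of $\CC$, and substitute $z_2=z_1+t^r$. The pulled-back local system has trivial monodromy around $t=0$. It therefore extends across the part of this divisor where $z_0,z_1,z_3,\dots,z_n$ are distinct, and the extension is still finite at infinity. Pushing a loop in the divisor to a small constant value of $t$ doubles the strand of $z_1$. So the restriction to $t=0$ is $\BV(Y;X_1\otimes X_2,X_3,\dots,X_n)$. The vector field $\partial/\partial z_0$ is regular along this divisor and tangent to it. By \eqref{eq:functorial}, $q$ extends continuously across the general points of $y_1=y_2$, with the value stated in \eqref{eq:cable}. By symmetry it extends across the general points of each $y_i=y_j$.

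Similarly, substitute $z_i=t^{-r}$. A loop of $z_i$ around all the other points acts by a conjugate of a double braiding. So the local system again extends across $t=0$, where $\partial/\partial z_0$ is regular. Hence $q$ is bounded near the general points of $y_i=0$. By the extension theorems of Riemann and Hartogs, $q$ is entire in $y$. Being homogeneous, it is a polynomial.
\end{proof}

\begin{lem}\label{lem:vanish}
All the polynomials $q(X_1,\dots,X_n)$ are zero.
\end{lem}
\begin{proof}
Extend $q$ multilinearly to the commutative semisimple algebra $K_0(\CC)\otimes\BC$. It suffices to evaluate it on primitive idempotents $e_1,\dots,e_n$.

Suppose that two of them differ, say $e_1e_2=0$. Consider $q(e_1,\dots,e_1,e_2,\dots,e_n)$ with $d+1$ copies of $e_1$. By \eqref{eq:cable}, it vanishes whenever the variable of one of these copies equals the variable of $e_2$. A polynomial of degree $d$ that vanishes on $d+1$ distinct hyperplanes is zero. Setting the variables of all the copies equal and using \eqref{eq:cable} again gives $q(e_1,\dots,e_n)=0$.

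Suppose now that all $e_i$ equal $e$. The unit is the sum of the primitive idempotents, so the first case gives $q(e,\dots,e)=q(e,\one,\dots,\one)$. This vanishes, because $\BV(Y;X,\one,\dots,\one)$ has finite cyclic monodromy for every object $X$.
\end{proof}

\begin{Thm}\label{thm:integral}
For every object $X$ of a braided fusion category and every $\beta\in B_n$, the eigenvalues of $\rho_n^X(\beta)$ are algebraic integers.
\end{Thm}
\begin{proof}
Let $\BV=\BV(X;X,\dots,X)$ on $\Conf_n$. By Lemma \ref{lem:vanish} and symmetry, $s_d(\BV)(\partial/\partial z_i)=0$ for all $d\ge1$ and all $i$. So all power sums of the numbers $\omega_1(\partial/\partial z_i),\dots,\omega_N(\partial/\partial z_i)$ vanish, and hence every $\omega_j$ is zero. The eigenvalues of a pure braid therefore have absolute value one over every finite place of $k$. They are thus algebraic integers. Every braid has a power that is pure.
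\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\CC$ has property F, so does every $\CC^\sigma$. Each $\CC^\sigma$ is then unitary by Theorem \ref{thm:unitary}, and $\CC$ is weakly integral by \eqref{eq:galois}.

Conversely, suppose that every $\CC^\sigma$ is unitary. Let $\Gamma$ be the image of $B_n$ on $H(X^{\otimes n})$, and let $N$ be the dimension of this space. By Theorem \ref{thm:integral}, the trace of an element of $\Gamma$ is an algebraic integer of $k$. All its conjugates have modulus at most $N$, since they are traces of braids in the unitary categories $\CC^\sigma$. So only finitely many traces occur. Now $\Gamma$ is a subgroup of a unitary group, in which the identity is the only element of trace $N$. Hence $\Gamma$ is a discrete subgroup of a compact group, and it is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:object}]
The category $\langle X\rangle$ has property F by Section \ref{ssec:galois}, so it is weakly integral by Theorem \ref{thm:main}.
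\end{proof}

\section{Hodge structures and the multiplicity-free case}\label{sec:mf}
We now prove Theorem \ref{thm:mf}. The argument has two parts:
\begin{itemize}
\item Hodge theory reduces the unitarity of $\CC$ to that of certain representations $L_{a,b}$ of $PB_4$;
\item the indefinite case of Section \ref{sec:unitary} gives an invariant Hermitian form on $L_{a,b}$, and the hypotheses of Theorem \ref{thm:mf} make it definite.
\end{itemize}

By a \emph{variation} we mean a polarizable complex variation of Hodge structure, graded by the first Hodge index, which may be rational. Thus it is a flat bundle with a smooth grading $\BV=\bigoplus_{h\in\BQ}\BV^h$ such that
\[
\nabla(\BV^h)\subseteq\CA^{1,0}(\BV^{h-1})\oplus\CA^1(\BV^h)\oplus\CA^{0,1}(\BV^{h+1}),
\]
and it has a \emph{polarization}: a flat Hermitian form for which the $\BV^h$ are orthogonal and definite of sign $(-1)^{\lfloor h\rfloor}$. We use the braided case of the existence and uniqueness theorem of \cite{God24}.

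\begin{Thm}[Godfard]\label{thm:godfard}
Let $\CC$ be a braided fusion category. The local systems $\Hom(c,W)$, for $c\in\Irr(\CC)$ and words $W$, carry variations over orbifold compactifications of the moduli spaces of configurations, compatibly with the gluing, vacuum and permutation isomorphisms. For any two such systems of variations there is a function $\mu:\Irr(\CC)\to\BQ$ such that their degrees on $\Hom(c,a_1\cdots a_n)$ differ by $\sum_i\mu(a_i)-\mu(c)$.
\end{Thm}

Fix such a system, and let $D_{a,b}\in\End(a\otimes b)$ act on each $\Hom(c,a\otimes b)$ as the degree operator. A full bracketing of $W$ determines a boundary point, reached through real configurations $z_1<\dots<z_n$. By compatibility with gluing, the degree operator at this point is the sum of the operators $D$ over the vertices of the bracketing tree.

By Deligne \cite[Proposition 1.13]{Del87}, a variation decomposes as $\bigoplus_i\BW_i\otimes N_i$. Here the $N_i$ are graded vector spaces, and the $\BW_i$ are variations on pairwise nonisomorphic irreducible local systems, each unique up to a shift of degree. This has two consequences. The local subsystem generated by a homogeneous vector of one fiber is a subvariation, since it has the form $\bigoplus_i\BW_i\otimes N_i'$ with each $N_i'$ graded. Also, a variation with unitarizable monodromy has a flat grading.

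For $a,b\in\Irr(\CC)$ put $w=\coev_{a\otimes b}$, and let $L_{a,b}\subseteq\Hom(\one,a\,b\,b^*a^*)$ be the $PB_4$-subrepresentation generated by $w$. Define $R_{a,b}\subseteq\End(a\otimes b)$ by
\[
L_{a,b}=\{(x\otimes\id)w: x\in R_{a,b}\}.
\]

\begin{lem}\label{lem:hodge}
Let $\CC$ be any braided fusion category.
\begin{enumerate}
\item The operator $D_{a,b}$ is the sum of an element of $R_{a,b}$ and a central element of $\End(a\otimes b)$.
\item If every $L_{a,b}$ has a $PB_4$-invariant inner product, then $\CC$ is unitary.
\end{enumerate}
\end{lem}
\begin{proof}
Transposition gives perfect pairings
\[
\Hom(c,W)\times\Hom(c^*,W^*)\to\BC,\qquad(f,g)\mapsto f^*\circ g,
\]
which are compatible with gluing and with the unit. Since $(c_{a,b})^*=c_{a^*,b^*}$, they are invariant when the braid generator $\sigma_i$ acts on the first space and $\sigma_{n-i}^{-1}$ on the second. The map $\sigma_i\mapsto\sigma_{n-i}^{-1}$ is induced by $(z_1,\dots,z_n)\mapsto(-\bar z_n,\dots,-\bar z_1)$. So the local system $\Hom(c,W)$ is the pullback of the dual of $\Hom(c^*,W^*)$ under this antiholomorphic map. Give the dual of a piece of degree $h$ the same degree $h$. Dualizing in this way interchanges $h-1$ and $h+1$ in the transversality condition, and the antiholomorphic pullback interchanges them again. We therefore get a second system of variations as in Theorem \ref{thm:godfard}. Its degree operator $D^\vee_{a,b}$ is the transpose of $D_{b^*,a^*}$, so that $(\id\otimes D_{b^*,a^*})w=(D_{a,b}^\vee\otimes\id)w$. By uniqueness,
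\begin{equation}\label{eq:shift}
D^\vee_{a,b}=D_{a,b}+\mu(a)+\mu(b)-\mu(c)\qquad\text{on }\Hom(c,a\otimes b).
\end{equation}

Let $\nu(c)$ be the degree of the line $\Hom(\one,c\otimes c^*)$. For the bracketing $(a(bb^*))a^*$, the vector $w$ is homogeneous of degree $\nu(a)+\nu(b)$. Hence $L_{a,b}$ is a subvariation. For the bracketing $(ab)(b^*a^*)$, the degree operator sends $w$ to $(Q\otimes\id)w$, where
\[
Q=D_{a,b}+D_{a,b}^\vee+\nu(c)\qquad\text{on }\Hom(c,a\otimes b).
\]
So $Q\in R_{a,b}$, and (1) follows from \eqref{eq:shift}.

Under the assumption of (2), the grading of $L_{a,b}$ is flat, so $Q=\nu(a)+\nu(b)$. By \eqref{eq:shift}, $D_{a,b}$ acts on $\Hom(c,a\otimes b)$ as the scalar $\lambda(a)+\lambda(b)-\lambda(c)$, where $\lambda=(\nu-\mu)/2$. Summing over a tree shows that each $\Hom(c,W)$ is concentrated in one degree. Its polarization is then definite, so the pure braid images have compact closure. Now apply Theorem \ref{thm:unitary}.
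\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mf}]
Let $\CC$ be pseudounitary and multiplicity-free. By Lemma \ref{lem:equiv}, it suffices to prove that the pseudounitary category $\DD=\CC_G$ is unitary.

For $\beta\in PB_4$ and objects $X,Y$, define $r_\beta\in\End(X\otimes Y)$ by $(r_\beta\otimes\id)\coev_{X\otimes Y}=\beta\cdot\coev_{X\otimes Y}$. These morphisms are natural in $X$ and $Y$, and they are preserved by braided tensor functors. For simple $X,Y\in\CC$ they commute with one another, since $\End(X\otimes Y)$ is commutative. Any $a,b\in\Irr(\DD)$ are summands of the images of such $X,Y$. Hence the elements of $R_{a,b}$ commute with one another. By Lemma \ref{lem:hodge}(1), they commute with $D_{a,b}$. From now on we work in $\DD$.

Choose polarizations of the summands $\Hom(c,W)$ of $H(Z^{\otimes n})$, and average their orthogonal sum over $B_n/PB_n$. The result is again a polarization, and it satisfies $(*)$. Lemma \ref{lem:tangle} provides the category $\TT$ with its involution. We claim that
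\[
T=\{x\in\End_\TT(ab): [D_{a,b},x]=0\}
\]
is a $C^*$-algebra under $\dagger$. Note that $R_{a,b}\subseteq T$.

All elements of the finite-dimensional algebra $\End_\TT(ab)$ can be written as in \eqref{eq:pair} with one list $\alpha=\beta$. Then $x\mapsto\tilde x=x\otimes u_\alpha v_\alpha=e_\alpha ye_\alpha$ is an injective, multiplicative, $\dagger$-preserving map to $A_n\subseteq M_n$, where $n$ is the length of $ab[\alpha]$. Choose a bracketing of $n+m$ letters in which the first $n$ are grouped in consecutive pairs. Let $\Pi$ be the corresponding degree operator on $H_m$, which is self-adjoint. Since each $p_{a_i\otimes a_i^*}$ is central in $\End(a_i\otimes a_i^*)$, we have
\[
[\Pi,\tilde x]=\widetilde{[D_{a,b},x]}\qquad\text{on }H_m.
\]
Let $x\in T$. Taking adjoints of $[\Pi,\tilde x]=0$ in $M_n$ and using \eqref{eq:embed} gives $x^\dagger\in T$. Moreover, $\tilde x$ preserves the graded pieces of $H_m$, which are orthogonal and definite. So $\tilde x^\dagger\tilde x$ and $\tilde x$ have the same rank on $H_m$, the adjoint being taken there. Hence $x^\dagger x=0$ forces $\tilde x=0$ in $M_n$, and so $x=0$. This proves the claim.

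Let $\tr$ be the spherical trace of $\DD$ with positive dimensions. It is positive on nonzero idempotents. By the spectral theorem in $T$, we have $\tr(x^\dagger x)>0$ for all nonzero $x\in T$. The vectors of $L_{a,b}$ are morphisms of $\TT$, so $(\xi,\eta)\mapsto\eta^\dagger\xi$ is a $PB_4$-invariant Hermitian form on $L_{a,b}$. As $w$ is a nested product of two nonzero cups, $w^\dagger$ is a nested product of two nonzero caps. Thus there is a constant $\kappa\ne0$ such that
\[
\bigl((x\otimes\id)w\bigr)^\dagger(x\otimes\id)w=w^\dagger(x^\dagger x\otimes\id)w=\kappa\tr(x^\dagger x)\qquad(x\in R_{a,b}).
\]
The form is therefore definite, and $\DD$ is unitary by Lemma \ref{lem:hodge}(2). This proves the first assertion.

If $\CC$ is weakly integral and multiplicity-free, then all its Galois conjugates are pseudounitary and multiplicity-free, hence unitary. The second assertion now follows from Theorem \ref{thm:main}.
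\end{proof}

Lemma \ref{lem:hodge} also reduces property F to a single representation, with no assumption on multiplicities.

\begin{Cor}
A braided fusion category has property F if and only if $\rho_4^Z(B_4)$ is finite, where $Z$ is the sum of its simple objects.
\end{Cor}
\begin{proof}
If this group is finite, then $PB_4$ has finite image on every $L_{a,b}$ in every Galois conjugate. Apply Lemma \ref{lem:hodge}(2) and Theorem \ref{thm:main}.
\end{proof}

\section{The property F conjecture and the existence of unitary structures}\label{sec:equiv}
What is left of the conjecture can be stated without reference to braidings.

\begin{Thm}\label{thm:equiv}
The following statements are equivalent.
\begin{enumerate}
\item The property F conjecture holds.
\item Every weakly integral braided fusion category is unitary.
\item Every weakly integral fusion category is unitary.
\end{enumerate}
\end{Thm}
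\begin{proof}
Weak integrality is Galois invariant, so (1) and (2) are equivalent by Theorem \ref{thm:main}. Clearly (3) implies (2). Assume (2), and let $\CA$ be a weakly integral fusion category. Its Drinfeld center has $\FPdim(\ZZ(\CA))=\FPdim(\CA)^2$, so it is unitary. The category $\CA$ is equivalent to the category of modules over a connected \'etale algebra $L$ in $\ZZ(\CA)$ \cite{DMNO13}, and hence to a fusion subcategory of the category of $L$-bimodules. A connected rigid algebra in a unitary fusion category, such as $L$, is isomorphic to a Q-system \cite{CGGH23}. The bimodules over a Q-system form a unitary category, so $\CA$ is unitary.
\end{proof}

\begin{rmk}
Weakly group-theoretical fusion categories are unitary \cite{GHR13}, and their class is closed under Galois conjugation. Thus Theorem \ref{thm:main} also recovers the finiteness theorem of \cite{GN21}. We do not know whether the statements of Theorem \ref{thm:equiv} hold in general. In our proof of Theorem \ref{thm:mf}, multiplicity-freeness is used only to show that $R_{a,b}$ commutes with $D_{a,b}$.
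\end{rmk}

\end{document}
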